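\documentclass[11pt]{article}
\usepackage{geometry,amssymb,amsmath,amsthm,enumerate,cite,hyperref}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Om}{\Omega}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{\bf Ginzburg--Landau minimizers in the mixed phase: the degree and spacing of individual vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns global minimizers of the two-dimensional Ginzburg--Landau energy in an applied field $b$ ranging from the first critical field to a small fixed fraction of the second. In most of this range the number of vortices diverges, and the available results describe them only on average. We prove that every zero of the order parameter is simple and has degree $+1$, and that any two zeros are at distance at least $cb^{-1/2}$. We also show that the zeros leave no holes larger than $Cb^{-1/2}$ in the bulk, find the width of the vortex-free boundary layer, and count the zeros in bulk discs of all sizes with an error of the order of the perimeter. Finally, every microscopic limit taken in the bulk is a ground state of the classical one-component plasma. The proofs compare a minimizer with the states obtained by adding, removing or moving a single vortex. This gives a logarithmic modulus of continuity for the induced field whose constant is exactly saturated by one vortex.
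\end{abstract}

\tableofcontents

\section{Introduction}

According to Abrikosov \cite{abrikosov}, a type-II superconductor placed in a magnetic field between its two critical values is pierced by an array of vortices. Each vortex carries one quantum of flux in the direction of the field, and neighboring vortices are about $b^{-1/2}$ apart, where $b$ is the field strength. Deriving this picture from the Ginzburg--Landau energy has been the subject of a large mathematical literature, starting with \cite{bbh,br} (see \cite{book} for an account).

We focus on global minimizers when the inverse $\eps$ of the Ginzburg--Landau parameter is small. The first critical field $H_{c_1}$ is then of order $|\log\eps|$ and the second is of order $\eps^{-2}$. For $b\le H_{c_1}+O(\log|\log\eps|)$, minimizers have boundedly many vortices, all of degree one, and their positions are known \cite{serfaty99,ss00a,ss03,book}. For larger fields, Sandier and Serfaty found the limiting vortex density \cite{ss00b,ss00c}. They then showed in \cite{ss12} that a blow-up at scale $b^{-1/2}$ around a randomly chosen point almost surely produces degree one vortices minimizing a Coulombian renormalized energy. These theorems come from expansions of the total energy, so they allow a vanishing proportion of exceptional vortices. They do not exclude antivortices, tight clusters or large holes.

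Some information on individual vortices is available. The classification of locally minimizing entire solutions \cite{bmr,shafrir,mironescu,sandier} implies that each zero has degree $\pm1$ and is isolated at the core scale $\eps$. This determines neither the sign nor what happens between the scales $\eps$ and $b^{-1/2}$. Contreras and Serfaty \cite{cs} and Contreras and Jerrard \cite{cj} constructed \emph{local} minimizers with a prescribed large number of vortices, for fields up to a small power of $1/\eps$, and \cite{cj} includes a quantitative separation estimate. For point charges with logarithmic interaction, separation at the natural scale is known \cite{ao,rns}. To our knowledge, it has remained open whether \emph{all} vortices of a global minimizer are positive and uniformly spaced in the mixed phase. We answer this question affirmatively for all fields up to $\eta_0\eps^{-2}$, with $\eta_0>0$ independent of $\eps$.

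Our approach is borrowed from the work of Muratov, Novaga and Zaleski on liquid drops carrying discrete charges \cite{mnz}. They compare a minimizer with the configuration in which one charge, together with its solvation sphere, has been evaporated or inserted. This bounds the potential felt by each charge and separates the charges, with no need for an expansion of the total energy. Here the vortex core replaces the solvation sphere and the induced field replaces the potential. A vortex can be evaporated by multiplying the order parameter by an antivortex, and the resulting change of energy can be computed however many other vortices are present.

Section \ref{s:model} describes the model and section \ref{s:main} contains the statements. Section \ref{s:field} derives the bounds on the induced field. Theorem \ref{t:sep} is proved in section \ref{s:sep}, and Theorems \ref{t:cover}, \ref{t:count} and \ref{t:limit} are proved in section \ref{s:distr}.

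\section{Model}\label{s:model}

Let $\Om\subset\R^2\simeq\C$ be a smooth, bounded, simply connected domain, the cross-section of a long superconducting cylinder in an axial field $b>0$ (often written $h_{\rm ex}$). A state consists of an order parameter $u\in H^1(\Om;\C)$ and a vector potential $A\in H^1(\Om;\R^2)$. Its energy is
\begin{equation}\label{G}
G(u,A):=\frac12\int_\Om\Big(|\nabla_Au|^2+(h-b)^2+\frac{(1-|u|^2)^2}{2\eps^2}\Big)dx,
\end{equation}
where $\nabla_A:=\nabla-iA$ and $h:=\curl A$ is the induced field. We write $\rho:=|u|$, $j:=\operatorname{Im}(\bar u\nabla_Au)$ and $\nabla^\perp:=(-\partial_2,\partial_1)$. Minimizers of $G$ exist, are smooth in $\overline\Om$ in a suitable gauge, and satisfy $\rho\le1$ and
\begin{equation}\label{EL}
\begin{aligned}
-\nabla_A^2u&=\eps^{-2}(1-\rho^2)u,&\quad -\nabla^\perp h&=j&&\text{in }\Om,\\
\nu\cdot\nabla_Au&=0,& h&=b&&\text{on }\partial\Om,
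\end{aligned}
\end{equation}
see \cite[Chapter 3]{book}. In particular,
\begin{equation}\label{rho}
\tfrac12\Delta\rho^2=|\nabla_Au|^2-\eps^{-2}\rho^2(1-\rho^2)\ \text{ in }\Om,\qquad \partial_\nu\rho^2=0\ \text{ on }\partial\Om.
\end{equation}
We always extend $h$ by the value $b$ outside $\Om$. The zero set of $u$ is denoted by $Z$, and $D(x):=\dist(x,\R^2\setminus\Om)$.

To identify the relevant range of fields, let $h_0$ solve $\Delta h_0=h_0$ in $\Om$ with $h_0=1$ on $\partial\Om$, and put $\lambda_\Om:=(2\max(1-h_0))^{-1}$. Since $h_0>0$, we have $\lambda_\Om>\frac12$. If $\lambda<\lambda_\Om$ and $\eps$ is small, minimizers with $b\le\lambda|\log\eps|$ have no zeros \cite{ss00a,book}. We therefore lose nothing by fixing $\lambda_0\in(\frac12,\lambda_\Om)$ and assuming throughout that
\begin{equation}\label{range}
b\ge\lambda_0|\log\eps|,\qquad \eps+\eps^2b\le\eta_0,
\end{equation}
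with $\eta_0>0$ small. The natural quantities in this range are
\begin{equation}
\ell:=b^{-1/2},\qquad \Lambda:=\log(\ell/\eps),\qquad w:=\ell\sqrt\Lambda .
\end{equation}
They are the expected distance between vortices, the self-energy of a vortex in units of $\pi$, and the expected width of the boundary layer. As $\eps+\eps^2b\to0$ we have $\ell\to0$ and $\Lambda\to\infty$, while $w^2\le2$.

We will use one result on the mean-field limit \cite{ss00b}, \cite[Chapter 7]{book}. If $\eps\to0$ and $b/|\log\eps|\to\lambda\in(\lambda_\Om,\infty)$, then
\begin{equation}\label{mf}
h/b\to h_*\quad\text{in }L^1(\Om),
\end{equation}
where $h_*$ minimizes $\int_\Om(|\nabla g|^2+g^2)$ among $g\in1+H^1_0(\Om)$ with $g\ge1-\frac1{2\lambda}$. The function $h_*$ is continuous, and we set $\omega_\lambda:=\{h_*=1-\frac1{2\lambda}\}$.

From now on $(u,A)$ is a minimizer of $G$. The constants $c,C>0$ depend only on $\Om$ and $\lambda_0$, unless a further dependence is shown by a subscript. The symbol $o(1)$ denotes a quantity that tends to zero with $\eps+\eps^2b$, uniformly over minimizers and over points of the plane. All lemmas are stated for $\eta_0$ small enough. Both this threshold and the rate in $o(1)$ may depend on parameters, such as $L$ or $K$, that have been fixed beforehand.

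\section{Main results}\label{s:main}

Our first result concerns all the vortices of a minimizer, including those nearest to the boundary.

\begin{theorem}\label{t:sep}
There exist $\eta_0,c>0$ such that, under \eqref{range}, the zero set $Z$ of any minimizer is a finite subset of $\Om$. Every zero is nondegenerate and has degree $+1$, and
\[
|z-z'|\ge c\,\ell\qquad\text{for all distinct }z,z'\in Z.
\]
\end{theorem}

We next show that this scale is optimal and locate the region occupied by the vortices.

\begin{theorem}\label{t:cover}
There exist $\eta_0,c,C,C_*>0$ such that the following holds under \eqref{range}. Call a point $y$ \emph{covered} if $\dist(y,Z)\le C_*\ell$.
\begin{enumerate}[(i)]
\item Every zero $z$ satisfies $D(z)\ge cw$, and every point $y$ with $D(y)\ge Cw$ is covered.
\item Let $\eps\to0$ with $|\log\eps|\ll b\ll\eps^{-2}$, and fix $\theta\in(0,1)$. Then eventually every zero satisfies $D(z)>(1-\theta)w$, and every point with $D(y)\ge(1+\theta)w$ is covered.
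\item Let $\eps\to0$ with $b/|\log\eps|\to\lambda\in(\lambda_\Om,\infty)$. Then all accumulation points of the zeros lie in $\omega_\lambda$, and any compact subset of the interior of $\omega_\lambda$ eventually consists of covered points.
\end{enumerate}
\end{theorem}

In the covered region the vortices can be counted at every scale.

\begin{theorem}\label{t:count}
There exist $\eta_0,C>0$ such that, under \eqref{range}, every disc $B_r(p)$ consisting of covered points satisfies
\[
\Big|\#(Z\cap B_r(p))-\frac{b-\Lambda/2}{2\pi}\,|B_r(p)|\Big|\le C\Big(1+\frac r\ell\Big).
\]
\end{theorem}

Lastly, we identify the microscopic limits. The energy per unit area used in \cite{ss12} does not see isolated defects. The next statement holds around every bulk point and concerns arbitrary finite rearrangements.

\begin{theorem}\label{t:limit}
Consider a sequence of minimizers satisfying \eqref{range} with $\eps+\eps^2b\to0$, and a sequence of points $p$ such that, for each $L$, the disc $B_{L\ell}(p)$ eventually consists of covered points. Along a subsequence, $1-\Lambda/(2b)\to m\in(0,1]$, the sets $(Z-p)/\ell$ converge locally to a uniformly discrete and relatively dense set $X$, and the functions $h(p+\ell\,\cdot)$, minus suitable constants, converge as distributions to a solution of
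\begin{equation}\label{jellium}
-\Delta H=2\pi\sum_{a\in X}\delta_a-m\quad\text{in }\R^2.
\end{equation}
Moreover, let $a_1,\dots,a_N\in X$ be distinct and put $V:=H+\sum_{i=1}^N\log|\cdot-a_i|$. Then $(a_1,\dots,a_N)$ minimizes
\begin{equation}\label{WN}
\mathcal W(y_1,\dots,y_N):=\sum_{i}V(y_i)-\sum_{i<k}\log|y_i-y_k|\quad\text{over }(\R^2)^N.
\end{equation}
\end{theorem}

Here $V$ is the potential of the background and of the remaining points, so $X$ is a ground state of the one-component plasma. We make no claim that $X$ is a triangular lattice, nor about fields above $\eta_0\eps^{-2}$.

\subsection{Structure of the proof}

We first recall the description of the vortex cores in Lemma \ref{l:core}. We then multiply $u$ by a vortex--antivortex pair and compute the change of energy with an identity of Lassoued--Mironescu type \cite{lm}. This gives the central estimate, Proposition \ref{p:mod}:
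\[
|h(p)-h(q)|\le\log(1+|p-q|/\eps)+C .
\]
The factor $1$ in front of the logarithm is essential, because one vortex already produces a peak of $h$ of this height. The rest of the proof shows that there is no room for anything more.

We work at the scale of the smallest distance between vortices. Lemma \ref{l:defect} shows that $h$ solves the London equation there up to a small error. By Liouville's theorem, $h$ is flat at leading order away from the cores (Lemma \ref{l:flat}). A vortex near an antivortex, or near the boundary, would then violate Proposition \ref{p:mod} by a factor of two. Close pairs of equal sign and negative vortices are excluded by the Jensen formula in Lemma \ref{l:jensen}. For close pairs this adapts the superharmonicity argument for point charges that is attributed to Lieb in \cite{rns}.

Once the vortices are separated, a mollification of $h$ behaves like a solution of an obstacle problem. The nondegeneracy argument from that theory \cite{caffarelli} excludes holes and leads to Theorems \ref{t:cover} and \ref{t:count}. Theorem \ref{t:limit} follows by moving several vortices at once, this time keeping track of the core energies.

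\section{Bounds on the induced field}\label{s:field}

\subsection{Vortex cores}

Let $E(U;B):=\int_B\big(\frac12|\nabla U|^2+\frac14(1-|U|^2)^2\big)$. We rely on the following classification, which combines \cite{bmr,shafrir,mironescu,sandier}; see also \cite[Chapter 3]{book}.

\begin{theorem}\label{t:class}
Let $U\in H^1_{loc}(\R^2;\C)$ satisfy $|U|\le1$ and $E(U+\zeta;B)\ge E(U;B)$ for all discs $B$ and all $\zeta\in C_c^\infty(B;\C)$. Then either $U$ is a constant of modulus one or, up to a translation, complex conjugation and a constant phase, $U$ equals the radial vortex $\psi(x)=f(|x|)x/|x|$. Here $f$ is increasing, $f(0)=0$, $f'(0)>0$, and at infinity $1-f(r)=O(r^{-2})$ and $|\nabla\psi(x)|=O(|x|^{-1})$.
\end{theorem}

The next lemma is a standard consequence. We include the proof because we need it up to the boundary.

\begin{lemma}\label{l:core}
The set $Z=\{z_k\}$ is finite and contained in $\Om$, and each $z_k$ is nondegenerate, of degree $d_k=\pm1$. The length
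\begin{equation}\label{rstar}
r_*:=\min\Big\{\ell,\ \min_{k\ne l}|z_k-z_l|,\ \min_kD(z_k)\Big\}
\end{equation}
satisfies $\eps/r_*=o(1)$. Furthermore,
\begin{equation}\label{core}
|\nabla h|\le|\nabla_Au|\le\frac C\eps,\qquad \rho\ge c\min\Big\{1,\frac{\dist(\cdot,Z)}\eps\Big\},
\end{equation}
and $\rho^2\ge\frac12$ wherever $\dist(\cdot,Z)\ge C\eps$.
\end{lemma}

\begin{proof}
Take any sequence of minimizers with $\eps+\eps^2b\to0$ and any points $p\in\overline\Om$. Comparison with $u=0$, $h=b$ gives $G(u,A)\le|\Om|/(4\eps^2)$. Since $|\nabla h|=|j|\le|\nabla_Au|$ and $h=b$ on $\partial\Om$, we get $\|h-b\|_{L^4}\le C/\eps$. On $\tilde\Om:=(\Om-p)/\eps$ set $\tilde u:=u(p+\eps\,\cdot)$, $\tilde A:=\eps A(p+\eps\,\cdot)$ and $\tilde h:=\curl\tilde A$. Then $\|\tilde h-\eps^2b\|_{L^4(\tilde\Om)}\le C\eps^{1/2}$.

Let $R\to\infty$ so slowly that the Biot--Savart field of $\tilde h\mathbf 1_{\tilde\Om\cap B_R}$ tends to zero in $W^{1,4}(B_R)$. After a change of gauge, $\tilde A$ equals this divergence-free field in $\tilde\Om\cap B_R$. By \eqref{EL},
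\[
-\Delta\tilde u=-2i\tilde A\cdot\nabla\tilde u-|\tilde A|^2\tilde u+(1-|\tilde u|^2)\tilde u,\qquad \partial_\nu\tilde u=i(\tilde A\cdot\nu)\tilde u\ \text{ on }\partial\tilde\Om .
\]
As $|\tilde u|\le1$, the interior and boundary elliptic estimates bound $\tilde u$ in $W^{2,4}$ on bounded sets. Along a subsequence, $\tilde\Om$ tends to the plane or to a half-plane, and $\tilde u\to U$ in $C^1_{loc}$ up to the boundary.

Using $(\tilde u+\zeta,\tilde A)$ as a competitor, with $\zeta\in C_c^\infty(\R^2;\C)$, we see that $U$ minimizes $E$ under such perturbations, with no condition on the edge of the half-plane. In the half-plane case, the even extension of $U$ is therefore locally minimizing in $\R^2$, since each half of a competitor is a competitor for $U$. An even map has winding number zero on large circles centered on the edge, so Theorem \ref{t:class} shows that $U$ is a constant of modulus one. In the case of the plane, $U$ is such a constant or a radial vortex.

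Each assertion now follows by contradiction, centering the blow-up at a point where it fails. The $C^1$ bound gives the first estimate in \eqref{core}. If $\rho(p)^2\le\frac12$, then $U$ is a vortex in the whole plane, centered within distance $f^{-1}(2^{-1/2})$ of the origin. Its only zero is nondegenerate. By $C^1$ convergence, in any large fixed disc $\tilde u$ eventually has exactly one zero, this zero is nondegenerate, and $|\tilde u|$ grows linearly near it. Together with $\eps/\ell\to0$, this gives the remaining assertions.
\end{proof}

\subsection{Adding and removing a vortex}

For a Lipschitz map $v$ we write $j_v:=\operatorname{Im}(\bar v\nabla v)$. We denote by $G(\cdot\,;\Om')$ the integral \eqref{G} taken over $\Om'$.

\begin{lemma}\label{l:split}
Let $\Om'$ be $\Om$ with finitely many (possibly no) disjoint closed discs removed. Let $v:\Om'\to\C$ be Lipschitz, with $|v|=1$ on the boundaries of these discs. Then
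\begin{equation}\label{split}
G(uv,A;\Om')-G(u,A;\Om')\le\int_{\Om'}\Big(\frac12|\nabla v|^2+\frac{(1-|v|^2)^2}{4\eps^2}+j\cdot j_v\Big).
\end{equation}
\end{lemma}

\begin{proof}
We have the pointwise identities
\begin{align*}
|\nabla_A(uv)|^2&=|v|^2|\nabla_Au|^2+\rho^2|\nabla v|^2+\tfrac12\nabla\rho^2\cdot\nabla|v|^2+2j\cdot j_v,\\
(1-|uv|^2)^2&=(1-\rho^2)^2+2\rho^2(1-\rho^2)(1-|v|^2)+\rho^4(1-|v|^2)^2.
\end{align*}
Multiplying \eqref{rho} by $1-|v|^2$ and integrating by parts gives
\[
\int_{\Om'}\tfrac12\nabla\rho^2\cdot\nabla|v|^2=\int_{\Om'}(1-|v|^2)\big(|\nabla_Au|^2-\eps^{-2}\rho^2(1-\rho^2)\big).
\]
Hence the left side of \eqref{split} equals
\[
\int_{\Om'}\Big(\frac{\rho^2}2|\nabla v|^2+\frac{\rho^4(1-|v|^2)^2}{4\eps^2}+j\cdot j_v\Big),
\]
and we conclude using $\rho\le1$.
\end{proof}

\begin{proposition}\label{p:mod}
For all $p,q\in\R^2$,
\begin{align}
|h(p)-h(q)|&\le\log(1+|p-q|/\eps)+C,\label{mod}\\
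|h(p)-b|&\le\tfrac12\log(1+D(p)/\eps)+C.\label{modb}
\end{align}
In particular, $c_0b\le h\le2b$ for some $c_0>0$.
\end{proposition}

\begin{proof}
By \eqref{core} we may assume that $d:=|p-q|\ge2\eps$ in \eqref{mod}, and that $D(p)\ge2\eps$ in \eqref{modb}. Set
\[
v:=\chi\,\frac{x-q}{|x-q|}\,\frac{|x-p|}{x-p},\qquad \chi:=\min\Big\{1,\frac{|x-p|}\eps,\frac{|x-q|}\eps\Big\},\qquad \Phi:=\log\frac{|x-q|}{|x-p|}.
\]
Then $v$ is Lipschitz, $j_v=\chi^2\nabla^\perp\Phi$, $|\nabla v|^2=|\nabla\chi|^2+\chi^2|\nabla\Phi|^2$, and
\[
|\nabla\Phi|=\frac d{|x-p||x-q|}.
\]
By \eqref{core}, we have $\int_\Om(1-\chi^2)|j||\nabla\Phi|\le C$. Since $j=-\nabla^\perp h$ and $h-b$ is Lipschitz with compact support,
\[
\int_\Om j\cdot j_v=-\int_{\R^2}\nabla h\cdot\nabla\Phi+O(1)=2\pi\big(h(q)-h(p)\big)+O(1).
\]
The potential term in \eqref{split} is bounded by a constant. Applying Lemma \ref{l:split} in $\Om$ to $v$ and to $\bar v$, we obtain from minimality
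\begin{equation}\label{dip}
|h(p)-h(q)|\le\frac1{4\pi}\int_\Om|\nabla v|^2+C.
\end{equation}

In $B_{d/2}(p)$ we have $|\nabla\Phi|\le|x-p|^{-1}+2/d$. This disc therefore contributes at most $2\pi\log(d/\eps)+C$ to $\int|\nabla v|^2$, and the same holds for $B_{d/2}(q)$. By scaling, the rest of the plane contributes at most $C$. This proves \eqref{mod}.

For \eqref{modb}, the exterior disc condition provides a point $q$ with $D(p)\le d\le2D(p)$ and $\dist(q,\Om)\ge cd$. Then $h(q)=b$, and $\Om\cap B_{d/2}(q)$ contributes at most $C$. Thus \eqref{dip} gives \eqref{modb}. Finally, $|h-b|\le\frac12|\log\eps|+C\le b/(2\lambda_0)+C$ with $2\lambda_0>1$, which yields the last assertion.
\end{proof}

\section{Degrees and separation}\label{s:sep}

\subsection{Preliminaries}

In $\Om\setminus Z$ define
\[
J:=j/\rho^2,\qquad \xi:=J-j=(1-\rho^2)J,
\]
and extend $\xi$ by zero outside $\Om$. Locally $u=\rho e^{i\varphi}$ and $J=\nabla\varphi-A$. Thus $\curl J=-h$ away from $Z$, and the circulation of $J$ on small circles around $z_k$ tends to $2\pi d_k$. By \eqref{core},
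\begin{equation}\label{J}
|J|\le|\nabla_Au|/\rho\le C/\min\{\eps,\dist(\cdot,Z)\}.
\end{equation}
We integrate by parts outside small discs around the zeros and let their radii vanish. For every Lipschitz function $g$ vanishing on $\partial\Om$, this gives
\begin{equation}\label{weakJ}
-\int_\Om J\cdot\nabla^\perp g=2\pi\sum_kd_kg(z_k)-\int_\Om hg.
\end{equation}
Since $J=-\nabla^\perp h+\xi$, an equivalent form is the London equation with an error term:
\begin{equation}\label{london}
\int_\Om(\nabla h\cdot\nabla g+hg)=2\pi\sum_kd_kg(z_k)+\int_\Om\xi\cdot\nabla^\perp g.
\end{equation}

\begin{lemma}\label{l:defect}
Let $p\in\R^2$, $\eps\le t\le r_*$ and $\Lambda_t:=\log(2t/\eps)$. Then
\[
\int_{B_t(p)}|\nabla h|^2\le C\Lambda_t^2,\qquad \int_{B_t(p)}|\xi|\le C\eps\Lambda_t^2.
\]
\end{lemma}

\begin{proof}
Choose $\zeta\in C_c^\infty(B_{2t}(p);[0,1])$ with $\zeta=1$ on $B_t(p)$ and $|\nabla\zeta|\le C/t$. Let $S:=\Om\cap B_{2t}(p)\cap\{\rho^2<\frac12\}$. The disc $B_{3r_*}(p)$ contains boundedly many zeros, so Lemma \ref{l:core} and \eqref{J} give
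\begin{equation}\label{S}
|S|\le C\eps^2,\qquad \int_S|J|\le C\eps,\qquad \int_S|\nabla\rho|^2\le C.
\end{equation}
Put $h_1:=h(p)$ if $B_{2t}(p)\subset\Om$, and $h_1:=b$ otherwise. By \eqref{mod}, $|h-h_1|\le C\Lambda_t$ in $B_{2t}(p)$. We take $g=\zeta^2(h-h_1)$ in \eqref{weakJ} and write $I^2:=\int_\Om\zeta^2\rho^2|J|^2$. Using $h\le2b$, $bt^2\le1$ and \eqref{S}, we find
\[
I^2\le C\Lambda_t+\frac{C\Lambda_t}t\int_\Om\zeta|J|\le C\Lambda_t+\frac{C\Lambda_t}t(\eps+tI).
\]
Hence $I\le C\Lambda_t$. The first estimate follows from $|\nabla h|\le\rho|J|$.

Next we multiply \eqref{rho} by $\zeta^2(1-\rho^2)$ and use $|\nabla_Au|^2=|\nabla\rho|^2+\rho^2|J|^2$. After an integration by parts and Young's inequality,
\[
\frac1{\eps^2}\int_\Om\zeta^2\rho^2(1-\rho^2)^2\le\int_\Om\zeta^2(1-2\rho^2)|\nabla\rho|^2+I^2+\int_\Om|\nabla\zeta|^2\le C\Lambda_t^2,
\]
because the first integrand on the right is positive only on $S$. Outside $S$ we have
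\[
|\xi|\le2\rho(1-\rho^2)\cdot\rho|J|.
\]
The second estimate now follows from the Cauchy--Schwarz inequality and \eqref{S}.
\end{proof}

We denote by $\bar h(p,r)$ the mean of $h$ on the circle $\partial B_r(p)$.

\begin{lemma}\label{l:jensen}
Let $\eps\le s\le r\le D(p)$ and $g(x):=\log^+\big(r/\max\{|x-p|,s\}\big)$. Then
\begin{equation}\label{jensen}
\bar h(p,s)-\bar h(p,r)=\sum_kd_kg(z_k)-\frac1{2\pi}\int hg+O\Big(\sqrt{\frac\eps s}+\frac r{r_*}\sqrt{\frac\eps{r_*}}\Big).
\end{equation}
In particular, fix $L\ge1$ and let $\eps\le r\le\min\{Lr_*,D(z_k)\}$. Then there is $\beta\in[c_0/4,1/2]$ such that
\begin{equation}\label{jensen2}
h(z_k)-\bar h(z_k,r)=d_k\log\frac r\eps+\sum_{l\ne k}d_l\log^+\frac r{|z_l-z_k|}-\beta br^2+O(1),
\end{equation}
where the bound on $O(1)$ does not depend on $L$.
\end{lemma}

\begin{proof}
We insert $g$ into \eqref{london} and note that $\int\nabla h\cdot\nabla g=2\pi(\bar h(p,s)-\bar h(p,r))$. The error term is at most the integral of $|\xi|/|x-p|$ over $\{s<|x-p|<r\}$, which we split into dyadic annuli $\{t\le|x-p|<2t\}$. If $2t\le r_*$, Lemma \ref{l:defect} bounds the contribution of the annulus by $C(\eps/t)\Lambda_{2t}^2\le C\sqrt{\eps/t}$. Otherwise we cover it by $C(t/r_*)^2$ discs of radius $r_*$, and obtain the bound $C(t/r_*)\sqrt{\eps/r_*}$. Summing over $t$ proves \eqref{jensen}.

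For \eqref{jensen2}, take $p=z_k$ and $s=\eps$. By \eqref{core}, $\bar h(z_k,\eps)=h(z_k)+O(1)$. Moreover, $\frac1{2\pi}\int g=\frac14(r^2-\eps^2)$, $c_0b\le h\le2b$ and $b\eps^2\le1$. Finally, $L\sqrt{\eps/r_*}\le1$ when $\eta_0$ is small enough depending on $L$.
\end{proof}

\subsection{Flatness of the field}

Put $\Lambda_*:=\log(r_*/\eps)$, which tends to infinity by Lemma \ref{l:core}.

\begin{lemma}\label{l:flat}
Fix $L\ge1$. For every $p\in\R^2$ there is a number $h_p$ such that
\[
r_*^{-2}\int_{B_{Lr_*}(p)}|h-h_p|=o(\Lambda_*).
\]
\end{lemma}

\begin{proof}
Take a sequence of minimizers with $\eps+\eps^2b\to0$ and any points $p$. Define
\[
H_n(x):=\frac{h(p+r_*x)-h(p)}{\Lambda_*}.
\]
It suffices to show that a subsequence converges in $L^1_{loc}$ to a constant. By \eqref{mod}, $|H_n(x)|\le1+(\log(1+|x|)+C)/\Lambda_*$. By Lemma \ref{l:defect}, $\nabla H_n$ is bounded in $L^2_{loc}$. Thus a subsequence converges weakly in $H^1_{loc}(\R^2)$, and strongly in $L^2_{loc}$, to a function $H_\infty$ with $|H_\infty|\le1$. Since $r_*\le\ell\to0$, we may assume that $(\Om-p)/r_*$ tends to a set $\Om_\infty$ which is the plane, a half-plane, or empty.

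Let $g\in C_c^\infty(\Om_\infty)$ and test \eqref{london} with $g((\cdot-p)/r_*)$. The support contains boundedly many zeros, and $br_*^2\le1$. The term containing $\xi$ is $O(\eps\Lambda_*^2/r_*)=o(1)$. Hence $\Lambda_*\int\nabla H_n\cdot\nabla g$ is bounded, and $H_\infty$ is harmonic in $\Om_\infty$. Outside $\Om_\infty$ it is constant, because $h=b$ outside $\Om$. Liouville's theorem, applied after an odd reflection in the half-plane case, shows that $H_\infty$ is constant in $\R^2$.
\end{proof}

\begin{lemma}\label{l:opp}
Fix $L\ge1$. Then $D(z_k)>Lr_*$ for all $k$, and $d_k=d_l$ whenever $|z_k-z_l|\le Lr_*$.
\end{lemma}

\begin{proof}
Let $M_k$ be the mean of $h$ over the annulus $\{r_*/2<|x-z_k|<r_*\}$. Averaging \eqref{jensen2} over the corresponding radii gives
\begin{equation}\label{peak}
h(z_k)=M_k+d_k\Lambda_*+O(1).
\end{equation}
If $D(z_k)\le Lr_*$, then $B_{(L+2)r_*}(z_k)$ contains a disc of radius $r_*$ on which $h=b$. Lemma \ref{l:flat} gives $M_k=b+o(\Lambda_*)$, so $|h(z_k)-b|=(1+o(1))\Lambda_*$. This contradicts \eqref{modb}, by which $|h(z_k)-b|\le\frac12\Lambda_*+C_L$.

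If $|z_k-z_l|\le Lr_*$ and $d_k=-d_l$, Lemma \ref{l:flat} gives $M_k-M_l=o(\Lambda_*)$. Then $|h(z_k)-h(z_l)|=(2+o(1))\Lambda_*$ by \eqref{peak}. This contradicts \eqref{mod}, by which $|h(z_k)-h(z_l)|\le\Lambda_*+C_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sep}]
Fix $L\ge1$ and a zero $z_k$. By Lemma \ref{l:opp}, formula \eqref{jensen2} applies with $r=Lr_*$, and all the zeros contributing to it have degree $d_k$. On the other hand, \eqref{mod} gives
\[
d_k\big(h(z_k)-\bar h(z_k,r)\big)\le\log(r/\eps)+C.
\]
When we multiply \eqref{jensen2} by $d_k$ and compare, the terms $\log(r/\eps)$ cancel. We are left with
\begin{equation}\label{key}
\sum_{l\ne k}\log^+\frac{Lr_*}{|z_l-z_k|}\le d_k\beta L^2\frac{r_*^2}{\ell^2}+C_1,
\end{equation}
where $C_1>0$ does not depend on $L$.

By Lemma \ref{l:opp}, the minimum in \eqref{rstar} is not a distance to the boundary. So either $r_*=\ell$, or $r_*=|z_k-z_l|$ for some pair. In the second case we choose $\log L=C_1+1$, and \eqref{key} yields $1\le\frac12L^2r_*^2/\ell^2$. In both cases
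\begin{equation}\label{rl}
c\,\ell\le r_*\le\ell .
\end{equation}
If $d_k=-1$ for some $k$, then \eqref{key} and \eqref{rl} give $0\le C_1-\frac14c_0c^2L^2$. This is false once $L$ is a large enough constant. Only two values of $L$ have been used, so $\eta_0$ can be chosen accordingly. The remaining assertions are contained in Lemma \ref{l:core}.
\end{proof}

\section{Distribution of the vortices}\label{s:distr}

\subsection{Preliminaries}

We now know that all $d_k=1$, that \eqref{rl} holds, and hence that $\Lambda_*=\Lambda+O(1)$. Fix a nonnegative $\phi\in C_c^\infty(B_1)$ with integral one. Let $\phi_\ell:=\ell^{-2}\phi(\cdot/\ell)$, $\hat h:=h*\phi_\ell$ and $\hat\xi:=\xi*\phi_\ell$. By \eqref{london},
\begin{equation}\label{mollified}
-\Delta\hat h+\hat h=2\pi\sum_k\phi_\ell(\cdot-z_k)-\curl\hat\xi\quad\text{in }\{D>\ell\}.
\end{equation}
Lemma \ref{l:defect} gives $|\hat\xi|+\ell|\nabla\hat\xi|\le C\eps\Lambda^2/\ell^2=o(1/\ell)$. Therefore, in $\{D>\ell\}$,
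\begin{equation}\label{lap}
|\Delta\hat h|\le Cb,\qquad \Delta\hat h\le\hat h+o(b),\qquad \Delta\hat h=\hat h+o(b)\ \text{ where }\dist(\cdot,Z)\ge\ell .
\end{equation}
In addition, \eqref{modb} implies
\begin{equation}\label{Q}
|\hat h-b|\le\tfrac12\Lambda+\tfrac12\log(1+D/\ell)+C\quad\text{in }\R^2.
\end{equation}
The next lemma shows that near the vortices $\hat h$ is almost as small as \eqref{Q} allows.

\begin{lemma}\label{l:near}
Fix $K\ge1$. Every zero $z$ satisfies
\begin{equation}\label{L1}
\ell^{-2}\int_{B_{K\ell}(z)}|h-h(z)+\Lambda|\le C_K .
\end{equation}
Moreover, if $\dist(x,Z)\le K\ell$, then
\begin{align}
\hat h(x)&\le\hat h(y)+\log(1+|x-y|/\ell)+C_K\qquad\text{for all }y\in\R^2,\label{P1}\\
\hat h(x)&\le b-\tfrac12\Lambda+\tfrac12\log(1+D(x)/\ell)+C_K.\label{P2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{mod}, the function
\[
F(x):=h(x)-h(z)+\log(1+|x-z|/\eps)+C
\]
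is nonnegative, and it is bounded by a constant on $B_\eps(z)$. By Lemma \ref{l:opp} and \eqref{rl}, formula \eqref{jensen2} applies for $\eps\le r\le K\ell$. As all degrees are positive, it shows that the mean of $F$ on $\partial B_r(z)$ is at most $C+\frac12K^2$. Since
\[
h(x)-h(z)+\Lambda=F(x)-C-\log\frac{\eps+|x-z|}\ell,
\]
we obtain \eqref{L1}.

If $|x-z|\le K\ell$, then \eqref{L1} with $K+1$ in place of $K$ gives $\hat h(x)\le h(z)-\Lambda+C_K$. From $F\ge0$ we get
\[
\hat h(y)\ge h(z)-\Lambda-\log(1+|y-z|/\ell)-C
\]
for every $y$, and \eqref{P1} follows. Bounding $h(z)$ by \eqref{modb} gives \eqref{P2}.
\end{proof}

\subsection{Covering results}

\begin{lemma}\label{l:hole}
Let $c_1:=c_0/8$. There is $C_*>0$ with the following property. If $\overline B_R(y)\subset\{D>\ell\}$ and $\hat h-\hat h(y)<c_1bR^2$ on $\partial B_R(y)$, then $\dist(y,Z)\le C_*\ell$.
\end{lemma}

\begin{proof}
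The function $\hat h-c_1b|\cdot-y|^2$ is smaller on $\partial B_R(y)$ than at $y$. It therefore attains its maximum over $\overline B_R(y)$ at an interior point $x$, where $\Delta\hat h(x)\le4c_1b=\frac12c_0b$. Since $\hat h\ge c_0b$, \eqref{lap} forces $\dist(x,Z)<\ell$. Then \eqref{P1} gives
\[
c_1\frac{|x-y|^2}{\ell^2}\le\hat h(x)-\hat h(y)\le\log\Big(1+\frac{|x-y|}\ell\Big)+C,
\]
so $|x-y|\le C\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cover}]
We take $C_*$ from Lemma \ref{l:hole}.

(i) Let $D(y)=s\ell$ with $s\ge C_2\sqrt\Lambda$, and put $R:=D(y)/2$. By \eqref{Q}, the oscillation of $\hat h$ on $\overline B_R(y)$ is at most $\Lambda+\log(1+2s)+C$. For $C_2$ large, this is less than $c_1s^2/4=c_1bR^2$. Hence $y$ is covered, by Lemma \ref{l:hole}.

For the other assertion, recall that $w^2\le2$. We can thus fix a small $\theta_0\in(0,1)$ such that, with $w_0:=\theta_0w$, the function $D$ is smooth and $|\Delta D|\le1/(2w_0)$ in $\{0<D\le w_0\}$. On $\{D=\ell\}$ we have $|\hat h-b|=o(\Lambda)$, by Lemma \ref{l:flat} and the fact that $h=b$ outside $\Om$. On $\{D=w_0\}$ we have $|\hat h-b|\le\Lambda$, by \eqref{Q}. The barrier
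\[
\Psi:=K\Lambda\big(2D/w_0-D^2/w_0^2\big)
\]
satisfies $-\Delta\Psi\ge K\Lambda/w_0^2\ge Kb$ in $\{\ell<D<w_0\}$. For a large constant $K$, the maximum principle and \eqref{lap} therefore give
\begin{equation}\label{barrier}
|\hat h-b|\le o(\Lambda)+2K\Lambda D/w_0\quad\text{in }\{\ell\le D\le w_0\}.
\end{equation}
Every zero has $D(z)>\ell$, by Lemma \ref{l:opp} and \eqref{rl}. If also $D(z)\le w_0$, then \eqref{P2} gives $b-\hat h(z)\ge(\frac12-o(1))\Lambda$. Comparing with \eqref{barrier}, we obtain $D(z)\ge w_0/(5K)$.

(ii) Now $w\to0$, and $h/b\to1$ uniformly by \eqref{modb}. In view of (i), it suffices to consider a sequence of points $y$ with $D(y)/w\to t\in(0,\infty)$. We must show that eventually $y\notin Z$ if $t<1$, and that eventually $y$ is covered if $t>1$. Place the origin at the boundary point nearest to $y$, with inner normal $(0,1)$, and define
\[
\Xi_n(x):=\frac{b-\hat h(wx)}\Lambda .
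\]
The rescaled domains tend to $\{x_2>0\}$, and $\ell/w\to0$. We have $-\Delta\Xi_n=(\Delta\hat h)(wx)/b$. By \eqref{lap} and \eqref{Q}, a subsequence converges locally uniformly in $\{x_2>0\}$ to a function $\Xi$ with $|\Xi|\le\frac12$ and $-\Delta\Xi\le1$. By \eqref{barrier}, $\Xi$ vanishes continuously on $\{x_2=0\}$. By \eqref{P2}, any limit in $\{x_2>0\}$ of rescaled zeros lies in $\{\Xi=\frac12\}$. Hence \eqref{lap} gives $-\Delta\Xi=1$ in $\{\Xi<\frac12\}$.

The function $\Xi_*:=\frac12-\frac12(1-x_2)_+^2$ has the same properties. In the set $\{\Xi>\Xi_*\}$ we have $\Xi_*<\frac12$, so $\Xi-\Xi_*$ is subharmonic there. Thus $(\Xi-\Xi_*)_+$, extended by zero, is bounded and subharmonic in $\R^2$, and so it vanishes. Exchanging the two functions, we conclude that $\Xi=\Xi_*$.

If $t<1$, then $\Xi(0,t)<\frac12$, so eventually $y$ is not a zero. If $t>1$, take $R:=(t-1)w/2$. The oscillation of $\hat h$ on $\overline B_R(y)$ is then $o(\Lambda)=o(bR^2)$, and Lemma \ref{l:hole} applies.

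(iii) By \eqref{mf} and the bound on $\Delta\hat h$ in \eqref{lap}, $\hat h/b\to h_*$ locally uniformly in $\Om$. Since $w^2\to1/\lambda$, part (i) keeps the zeros in a compact subset of $\Om$. At each zero, \eqref{P2} gives $\hat h/b\le1-\frac1{2\lambda}+o(1)$, so all accumulation points lie in $\omega_\lambda$.

Given a compact subset of the interior of $\omega_\lambda$, choose $R>0$ so that its closed $R$-neighborhood lies in $\omega_\lambda$. The oscillation of $\hat h$ on this neighborhood is $o(b)$, and Lemma \ref{l:hole} applies again.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:count}]
Write $B:=B_r(p)$. Every point of $B_{r+\ell}(p)$ is within $(C_*+1)\ell$ of $Z$. By Theorem \ref{t:cover}(i), this disc lies in $\{D>\ell\}$. By \eqref{P1}, the oscillation of $\hat h$ on $B_\ell(x)$ is at most $C$ for each $x\in\overline B$. Together with $|\Delta\hat h|\le C\ell^{-2}$, the interior gradient estimate gives $|\nabla\hat h|\le C/\ell$ on $\overline B$. Integrating \eqref{mollified} over $B$, we get
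\[
2\pi\sum_k\int_B\phi_\ell(\cdot-z_k)=\int_B\hat h+O(r/\ell).
\]
By Theorem \ref{t:sep}, the sum on the left equals $\#(Z\cap B)+O(1+r/\ell)$. By \eqref{Q} and \eqref{P2},
\begin{equation}\label{level}
\hat h=b-\tfrac12\Lambda+O(\log b)\quad\text{at covered points}.
\end{equation}
Since $r$ is bounded, $r^2\log b\le Cr/\ell$, and the proof is complete.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem \ref{t:limit}]
We have $1-\frac1{2\lambda_0}\le1-\Lambda/(2b)\le1$, so $m$ exists along a subsequence. The same is true of $X$, by Theorem \ref{t:sep} and the covering assumption. Let $z$ be a zero nearest to $p$ and put $h_1:=h(z)-\Lambda$. By \eqref{L1}, the functions $h(p+\ell\,\cdot)-h_1$ are bounded in $L^1_{loc}$, so a subsequence converges to a distribution $H$. By \eqref{L1} and \eqref{level}, $h_1/b\to m$. Hence the bounded functions $h(p+\ell\,\cdot)/b$ tend to $m$ in $L^2_{loc}$. Passing to the limit in \eqref{london}, with the help of Lemma \ref{l:defect}, gives \eqref{jellium}.

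By continuity, it suffices to compare $(a_1,\dots,a_N)$ with distinct points $y_1,\dots,y_N\notin X$. Let $z_i$ be the zeros with $(z_i-p)/\ell\to a_i$, and let $q_i:=p+\ell y_i$. Fix a large number $R$. Below, $o(1)$ refers to the sequence with $R$ fixed, and constants may depend on the points $a_i$, $y_i$ but not on $R$.

We first compute the field near these points. Put $H_i:=\lim_{x\to a_i}(H(x)+\log|x-a_i|)$. By \eqref{jellium}, for small $r$ the mean of $H$ on $\partial B_r(a_i)$ is $H_i-\log r+mr^2/4$, and its mean on $\partial B_r(y_i)$ is $H(y_i)+mr^2/4$. Apply \eqref{jensen} with radii $R\eps$ and $r\ell$. The term $\frac1{2\pi}\int hg$ tends to $mr^2/4$. Averaging in $r$ against a smooth weight, we obtain
\begin{equation}\label{means}
\bar h(q_i,R\eps)-\bar h(z_i,R\eps)=H(y_i)-H_i-\log\frac\ell{R\eps}+O(R^{-1/2})+o(1).
\end{equation}

We now move the vortices from $z_i$ to $q_i$. On $\Om':=\Om\setminus\bigcup_i\overline B_{R\eps}(z_i)$ define
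\[
v:=\chi\prod_i\frac{x-q_i}{|x-q_i|}\,\frac{|x-z_i|}{x-z_i},\qquad \Phi:=\sum_i\log\frac{|x-q_i|}{|x-z_i|},
\]
where $\chi:=f(|x-q_i|/\eps)/f(R)$ in $B_{R\eps}(q_i)$ and $\chi:=1$ elsewhere. Our competitor keeps $A$ unchanged and has order parameter $uv$ in $\Om'$. We estimate the change of energy in three regions, using Lemma \ref{l:split} in $\Om'$.

In $B_{R\eps}(z_i)$ we use the coordinates and gauge from the proof of Lemma \ref{l:core}. Along a subsequence, $\tilde u$ tends to $\psi$ up to a constant phase, and $\tilde A\to0$. The rescaled trace of $uv$ on the circle thus tends in $C^1$ to a constant of modulus $f(R)$. We extend $uv$ to the disc by interpolating linearly along rays to this constant at the center. Apart from the unchanged magnetic term, the energy in the disc changes by
\[
\tfrac14\pi R^2(1-f(R)^2)^2-E(\psi;B_R)+o(1)=-E(\psi;B_R)+O(R^{-2})+o(1).
\]

In $B_{R\eps}(q_i)$ the blow-up limit of $u$ is constant, because there are no zeros within distance $c\ell$. Hence $\eps j\to0$ uniformly there. The contribution of this disc to the right side of \eqref{split} is
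\[
E(\psi/f(R);B_R)+o(1)\le E(\psi;B_R)+O(R^{-2}\log R)+o(1).
\]
The core energies of the first two regions therefore cancel.

In the remaining region $\Om''$ we have $|\nabla v|=|\nabla\Phi|$ and $j\cdot j_v=-\nabla h\cdot\nabla\Phi$. Green's formula in the plane with the $2N$ discs removed gives
\begin{multline*}
\frac1{4\pi}\int_{\Om''}|\nabla\Phi|^2\le N\log\frac\ell{R\eps}-\sum_{i<k}\log|y_i-y_k|\\
-\sum_{i<k}\log|a_i-a_k|+\sum_{i,k}\log|y_i-a_k|+o(1).
\end{multline*}
For any point $q$ we have
\[
-\int_{\R^2\setminus B_s(q)}\nabla h\cdot\nabla\log|\cdot-q|=2\pi(\bar h(q,s)-b).
\]
When $q$ is one of our $2N$ points, removing the other discs changes this integral by $O(R^2\eps/\ell)$, by \eqref{core}. Therefore
\[
\frac1{2\pi}\int_{\Om''}j\cdot j_v=\sum_i\big(\bar h(q_i,R\eps)-\bar h(z_i,R\eps)\big)+o(1).
\]

By minimality, the sum of all these contributions is nonnegative. We insert \eqref{means}, pass to the limit along the sequence, and then let $R\to\infty$. This yields
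\[
0\le\sum_i\big(H(y_i)-H_i\big)-\sum_{i<k}\log|y_i-y_k|-\sum_{i<k}\log|a_i-a_k|+\sum_{i,k}\log|y_i-a_k|.
\]
Since $V(y_i)=H(y_i)+\sum_k\log|y_i-a_k|$ and $V(a_i)=H_i+\sum_{k\ne i}\log|a_i-a_k|$, the right side equals $\mathcal W(y_1,\dots,y_N)-\mathcal W(a_1,\dots,a_N)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abrikosov}
A.~A. Abrikosov.
\newblock On the magnetic properties of superconductors of the second group.
\newblock {\em Sov. Phys. JETP}, 5:1174--1182, 1957.

\bibitem{ao}
Y.~Ameur and J.~Ortega-Cerd\`a.
\newblock Beurling--Landau densities of weighted Fekete sets and correlation kernel estimates.
\newblock {\em J. Funct. Anal.}, 263:1825--1861, 2012.

\bibitem{bbh}
F.~Bethuel, H.~Brezis, and F.~H\'elein.
\newblock {\em Ginzburg--Landau Vortices}.
\newblock Birkh\"auser, Boston, 1994.

\bibitem{br}
F.~Bethuel and T.~Rivi\`ere.
\newblock Vortices for a variational problem related to superconductivity.
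\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 12:243--303, 1995.

\bibitem{bmr}
H.~Brezis, F.~Merle, and T.~Rivi\`ere.
\newblock Quantization effects for $-\Delta u=u(1-|u|^2)$ in $\R^2$.
\newblock {\em Arch. Rational Mech. Anal.}, 126:35--58, 1994.

\bibitem{caffarelli}
L.~A. Caffarelli.
\newblock The obstacle problem revisited.
\newblock {\em J. Fourier Anal. Appl.}, 4:383--402, 1998.

\bibitem{cj}
A.~Contreras and R.~L. Jerrard.
\newblock Local minimizers with unbounded vorticity for the 2D Ginzburg--Landau functional.
\newblock {\em Comm. Pure Appl. Math.}, 75, 2022.

\bibitem{cs}
A.~Contreras and S.~Serfaty.
\newblock Large vorticity stable solutions to the Ginzburg--Landau equations.
\newblock {\em Indiana Univ. Math. J.}, 61:1737--1763, 2012.

\bibitem{lm}
L.~Lassoued and P.~Mironescu.
\newblock Ginzburg--Landau type energy with discontinuous constraint.
\newblock {\em J. Anal. Math.}, 77:1--26, 1999.

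\bibitem{mironescu}
P.~Mironescu.
\newblock Les minimiseurs locaux pour l'\'equation de Ginzburg--Landau sont \`a sym\'etrie radiale.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 323:593--598, 1996.

\bibitem{mnz}
C.~B. Muratov, M.~Novaga, and P.~Zaleski.
\newblock A variational model of charged drops in dielectrically matched binary fluids: the effect of charge discreteness.
\newblock arXiv:2303.05460, 2023.

\bibitem{rns}
S.~Rota Nodari and S.~Serfaty.
\newblock Renormalized energy equidistribution and local charge balance in 2D Coulomb systems.
\newblock {\em Int. Math. Res. Not.}, 2015(11):3035--3093, 2015.

\bibitem{sandier}
E.~Sandier.
\newblock Locally minimising solutions of $-\Delta u=u(1-|u|^2)$ in $\R^2$.
\newblock {\em Proc. Roy. Soc. Edinburgh Sect. A}, 128:349--358, 1998.

\bibitem{ss00a}
E.~Sandier and S.~Serfaty.
\newblock Global minimizers for the Ginzburg--Landau functional below the first critical magnetic field.
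\newblock {\em Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 17:119--145, 2000.

\bibitem{ss00b}
E.~Sandier and S.~Serfaty.
\newblock A rigorous derivation of a free-boundary problem arising in superconductivity.
\newblock {\em Ann. Sci. \'Ecole Norm. Sup.}, 33:561--592, 2000.

\bibitem{ss00c}
E.~Sandier and S.~Serfaty.
\newblock On the energy of type-II superconductors in the mixed phase.
\newblock {\em Rev. Math. Phys.}, 12:1219--1257, 2000.

\bibitem{ss03}
E.~Sandier and S.~Serfaty.
\newblock Ginzburg--Landau minimizers near the first critical field have bounded vorticity.
\newblock {\em Calc. Var. Partial Differential Equations}, 17:17--28, 2003.

\bibitem{book}
E.~Sandier and S.~Serfaty.
\newblock {\em Vortices in the Magnetic Ginzburg--Landau Model}.
\newblock Birkh\"auser, Boston, 2007.

\bibitem{ss12}
E.~Sandier and S.~Serfaty.
\newblock From the Ginzburg--Landau model to vortex lattice problems.
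\newblock {\em Comm. Math. Phys.}, 313:635--743, 2012.

\bibitem{serfaty99}
S.~Serfaty.
\newblock Local minimizers for the Ginzburg--Landau energy near critical magnetic field, I and II.
\newblock {\em Commun. Contemp. Math.}, 1:213--254 and 295--333, 1999.

\bibitem{shafrir}
I.~Shafrir.
\newblock Remarks on solutions of $-\Delta u=(1-|u|^2)u$ in $\R^2$.
\newblock {\em C. R. Acad. Sci. Paris S\'er. I Math.}, 318:327--331, 1994.

\end{thebibliography}

\end{document}
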